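\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\meas}{\operatorname{meas}}
\newcommand{\osc}{\operatorname{osc}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title{Small deviations of the argument of the Riemann zeta function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S(t)=\frac1\pi\Im\log\zeta(\frac12+it)$. Using the Riemann hypothesis, we show that the maximum of $\pi|S|$ on $[t,t+1]$ exceeds $\log\log T-\frac34\log\log\log T-y$ for all $t\in[T,2T]$ outside a set of measure $O(T\exp(-ce^{y/2}))$, uniformly in $y\ge0$. This is the lower bound of Fyodorov--Hiary--Keating type for $|S|$, with a doubly exponential tail. We prove a corresponding bound for the discrepancy of the zeros on every shorter scale, and we show that doubly exponential decay is the true behavior for deviations comparable to the leading term. We also show that every pattern of zero counts in $L$ consecutive Gram intervals has frequency $O(\exp(-c\sqrt L))$.
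\end{abstract}
\maketitle

\section{Introduction}
Let $N(t)$ count the zeros of $\zeta$ with ordinate in $(0,t]$, those at height $t$ having weight $1/2$, and let $S(t)=\frac1\pi\Im\log\zeta(\frac12+it)$, with the usual conventions. Then
\begin{equation}\label{rvm}
N(t)=\frac{\vartheta(t)}\pi+1+S(t),\qquad \vartheta'(t)=\frac12\log\frac t{2\pi}+O(t^{-2}).
\end{equation}
Write $\osc_If=\sup_If-\inf_If$. For $t\in[T,2T]$ and $L\le\log T$ put
\[
h=\frac{2\pi L}{\log T},\qquad \Delta_L(t)=\osc_{[t,t+h]}S .
\]
By \eqref{rvm}, $\Delta_L(t)$ is the discrepancy of the zeros in a window of $L$ mean spacings: the largest error made in counting the zeros of a subinterval by their expected number.

We assume the Riemann hypothesis (RH) throughout. A proof of RH by Alp\"oge, with Claude, was released in November 2026 with a formal verification; see Banks \cite{Ban}. We use only its statement. Granted that proof, all our results are unconditional.

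\subsection{Main result}
Dobner \cite{Dob} proved lower bounds for the frequency of large values of $S$. We ask how often a whole interval can avoid them. Put
\[
b(\ell)=\log\ell-\tfrac34\log\log\ell .
\]
The analogy with logarithmically correlated fields \cite{FHK} predicts that $\Delta_L(t)=\frac2\pi b(L)+O(1)$ for most $t$.

\begin{theorem}\label{main}
There is an absolute constant $c>0$ such that for large $T$, uniformly for $3\le\ell\le L\le\log T$,
\[
\meas\Big\{t\in[T,2T]:\Delta_L(t)\le\frac2\pi b(\ell)\Big\}\ll T\exp\big(-c\sqrt{L/\ell}\,\big).
\]
\end{theorem}

\begin{corollary}\label{fhk}
There is an absolute constant $c>0$ such that for large $T$ and all $y\ge0$,
\[
\meas\Big\{t\in[T,2T]:\pi\sup_{[t,t+1]}|S|\le\log\log T-\tfrac34\log\log\log T-y\Big\}\ll T\exp(-ce^{y/2}).
\]
\end{corollary}

To our knowledge only the leading term $\log\log T$ has been published for $S$, and with an exceptional set of measure $o(T)$ \cite{Naj}. The corollary gives the second term in the lower bound. If one gives up $\varepsilon\log\log T$, the exceptional set has measure $O(T\exp(-c(\log T)^{\varepsilon/2}))$.

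For bounded $\ell$ the method applies around an arbitrary profile. Let $g_r$ be the Gram points, defined by $\vartheta(g_r)=\pi r$, and let $\nu_r$ be the number of zeros with ordinate in $(g_r,g_{r+1}]$.

\begin{theorem}\label{gram}
There is an absolute constant $c>0$ such that for large $T$, uniformly over integers $1\le L\le\log T$ and words $w\in\mathbb Z^L$,
\[
\#\{r:g_r\in[T,2T],\ (\nu_r,\dots,\nu_{r+L-1})=w\}\ll T\log T\,\exp(-c\sqrt L).
\]
\end{theorem}

In particular $\gg\exp(c\sqrt L)$ distinct words of length $L$ occur. The word $(1,\dots,1)$ corresponds to $L$ consecutive successes of Gram's law.

\subsection{Proof methods}
The proof of Theorem \ref{main} has three parts. Selberg's convolution formula replaces $S$ by a sum over primes. In a random model of that sum, we show that the extreme values can be found by a search which examines the large primes at very few points. Finally we prove that such a search, if its observations carry a little noise, can barely distinguish the numbers $p^{-it}$ from independent random variables. This last step is the main new ingredient.

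In the other direction, a form of the resonance method produces windows in which the zeros are unusually regular.

\begin{theorem}\label{lower}
Fix $\alpha\in(1/\sqrt2,1)$. If $L$ is large in terms of $\alpha$, $L\le\log T$ and $\ell=L^\alpha$, then
\[
\meas\Big\{t\in[T,2T]:\Delta_L(t)\le\frac2\pi b(\ell)\Big\}\ge T\exp\big(-(L/\ell)^2\big).
\]
\end{theorem}

So in this range the decay is doubly exponential in $\log(L/\ell)$. The exponents $1/2$ and $2$ of $L/\ell$ do not match. We expect the truth to be $1$, but we do not prove this.

\subsection{Related work}
With RH available, the bounds of \cite{Dob} hold up to height $c\sqrt{\log T/\log\log T}$. The largest known values of $S$ are those of Bondarenko and Seip \cite{BS}. We do not improve on these, and the maximal order conjectured in \cite{FGH} remains open.

Fyodorov, Hiary and Keating \cite{FHK} conjectured that the maximum of $\log|\zeta|$ on a typical bounded segment of the critical line is $b(\log T)+O(1)$. Their random matrix law has a left tail of the shape $\exp(-Ce^y)$. The leading term was proved by Najnudel \cite{Naj} on RH, for both $\log|\zeta|$ and $\pi S$, and in \cite{ABBRS} without RH for $\log|\zeta|$. Arguin, Bourgade and Radziwi\l\l{} \cite{ABR1,ABR2} proved tightness for $\log|\zeta|$, with a bound for the left tail that decays like a power of $y$. For random unitary matrices see \cite{CMN}. Gram's law is known to fail for a positive proportion of intervals; see \cite{Tru}.

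Several of our tools are borrowed. The branching structure of the prime sums is from \cite{ABH}, and their coupling to a Gaussian field follows an idea of Saksman and Webb \cite{SW}. Giving higher polynomial degrees to smaller primes is due to Harper \cite{Har} and to Radziwi\l\l{} and Soundararajan \cite{RS}. Band-limited smoothing followed by Taylor expansion appears in \cite{DKN}, and for $\zeta$ in \cite{ABR1,HH}. The resonance method is Soundararajan's \cite{Sou}.

\section{Further details on proof methods}
This section is heuristic. Cut the window into $n$ cells, each of length about $1/\lambda_0$, where $\lambda_0\asymp n/h$. The primes with $\log p\le\lambda_0$ contribute nearly a constant on each cell. Those with $\lambda_0<\log p\le\ell\lambda_0$ give a logarithmically correlated field with $\ell$ degrees of freedom per cell. Its oscillation on a cell is usually $2b(\ell)+O(1)$, and different cells are nearly independent. So the chance that every cell fails should be $e^{-cn}$.

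To detect an event of probability $e^{-cn}$ we need polynomials of degree about $n$ in the largest primes. The mean value theorem for Dirichlet polynomials then requires $n\ell\lambda_0\ll\log T$, that is, $n^2\ell\ll L$. This explains the square root in Theorem \ref{main}. If the primes were truly independent we could take $n\asymp L/\ell$.

The difficulty is that a polynomial of degree $n$ can follow the largest primes at only about $n$ points, while the field has $n\ell$ degrees of freedom. We therefore reveal the primes in dyadic ranges of $\log p$, and discard the points that have fallen behind. When $k$ ranges remain, the primes are $2^k$ times cheaper than at the end, and it suffices to keep $O(2^{k/20})$ candidates per cell. The total cost is then a convergent geometric series. This is why only $O(1)$ is lost in the height.

\section{Convolution formula}
From now on $T$ is large. We use two laws for a sequence $z=(z_p)$ on the unit circle. Under $\P_T$, we have $z_p=p^{-it}$ with $t$ uniform in $[T,2T]$. Under $\P$, the $z_p$ are independent and uniform. The expectations are $\E_T$ and $\E$.

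The \emph{length} of a monomial $\prod z_p^{a_p}\bar z_p^{\,b_p}$ is $\prod p^{a_p+b_p}$. If all monomials of a polynomial $R$ have length at most $T^{1/3}$, then its distinct frequencies are $\gg T^{-2/3}$ apart. The mean value theorem \cite{MV} gives
\begin{equation}\label{mv}
\E_T|R|^2=(1+O(T^{-1/3}))\,\E|R|^2 .
\end{equation}

For a fixed Lipschitz function $\varphi$ on $[0,\infty)$ that vanishes beyond $1$, put
\[
D_{\varphi,\lambda}(t)=\sum_{k\ge2}\frac{\Lambda(k)}{\log k}\,\varphi\Big(\frac{\log k}\lambda\Big)k^{-1/2-it},\qquad
\Sigma(t)=\frac12\sum_{p\le(\log T)^6}p^{-1-2it}.
\]
If $\log\log T\le\lambda\le\log T$ and $T\le t\le3T$, then
\begin{equation}\label{powers}
D_{\varphi,\lambda}(t)=\sum_p\varphi\Big(\frac{\log p}\lambda\Big)p^{-1/2-it}+\varphi(0)\Sigma(t)+O(1).
\end{equation}
Indeed, cubes and higher powers contribute $O(1)$. For squares of primes $p\le(\log T)^6$, replacing the weight by $\varphi(0)$ costs $O(\lambda^{-1}\log\log T)$. The other squares contribute $O(1)$ by partial summation, since RH gives $\sum_{p\le x}p^{-2it}\log p\ll\sqrt x\log^2T$ for $x\le T$.

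Fix an even Schwartz function $\omega\ge0$ with integral $1$, whose transform $\hat\omega(\xi)=\int\omega(u)e^{-i\xi u}du$ is supported in $[-1,1]$. Put $\omega_\lambda(u)=\lambda\omega(\lambda u)$ and
\[
P_\lambda(u)=\Im\sum_p\hat\omega\Big(\frac{\log p}\lambda\Big)\frac{z_p}{p^{1/2+iu}},\qquad
M_t(u)=\pi\int_0^h\big(S(t+w)-S(t)\big)\omega_\lambda(w-u)\,dw .
\]
On $[0,h]$ the function $S(t+w)-S(t)$ takes values in an interval of length $\Delta_L(t)$ containing $0$. Hence
\begin{equation}\label{oscM}
\osc M_t\le\pi\Delta_L(t).
\end{equation}

\begin{lemma}\label{conv}
Let $L$ be large, $1\le n\le\sqrt L$ an integer, and $L^{2/5}/h\le\lambda\le\log T$. With $\P_T$-probability $1-O(e^{-n/2})$, the function $M_t-P_\lambda$ has oscillation $O(1)$ on every subinterval of $[h/3,2h/3]$ of length at most $1/n$.
\end{lemma}
\begin{proof}
On RH, Selberg's convolution formula \cite{Sel} (see \cite[Lemma 3]{Dob}) reads
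\[
\pi\int_{\mathbb R}S(t+w)\omega_\lambda(w-u)\,dw=\Im D_{\hat\omega,\lambda}(t+u)+O(1).
\]
For $u\in[h/3,2h/3]$ the left side is $\pi S(t)+M_t(u)+O(\mathcal T)$, where
\[
\mathcal T=\lambda^{-4}\int_{\mathbb R}\frac{|S(t+w)-S(t)|}{(h+|w|)^5}\,dw .
\]
Tsang's moment bound \cite[Theorem 4]{Tsa} gives $\E_T|S(t+w)-S(t)|^{2n}\le(Cn)^{2n}$ for $|w|\le1/\log T$. The $L^{2n}$ norm of $S(t+w)-S(t)$ is therefore $O(n(1+|w|\log T))$ for all $w$: use the triangle inequality if $|w|\le1$, and $S(x)\ll\log(|x|+2)$ otherwise. So the $L^{2n}$ norm of $\mathcal T$ is $\ll nL(\lambda h)^{-4}\le L^{-1/10}$, and $\P_T(\mathcal T>1)\le e^{-n}$.

By \eqref{powers} it remains to treat $\Sigma(t+u)$. Its terms with $p\le e^n$ have derivative $O(n)$ in total. By Sobolev's inequality and \eqref{mv}, the supremum over $u\in[0,2\pi]$ of the sum of the other terms has mean square $\ll\sum_{p>e^n}p^{-2}\log^2p\ll e^{-n/2}$.
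\end{proof}

\section{The random model}
Let $n,J\ge1$ be integers. Put
\[
\lambda_j=\frac{9n2^j}h,\qquad b_j=j\log2-\tfrac34\log j,\qquad\kappa=\tfrac1{200},\qquad\beta=2+\kappa .
\]
Note that $\lambda_0\ge n$. The \emph{cells} are the intervals $I_a=h/3+\lambda_0^{-1}[3a,3a+1)$ for $0\le a<n$. They lie in $[h/3,2h/3]$. Each cell splits into $2^j$ half-open intervals of length $1/\lambda_j$, which we call \emph{intervals of level $j$}.

Write $P_{\lambda_J}=X_0+\dots+X_J$, where $X_0$ contains the primes with $\log p\le\lambda_0$ and $X_j$ those with $\lambda_{j-1}<\log p\le\lambda_j$. Put $W_j=X_1+\dots+X_j$. We abbreviate $k=J-j$.

A cell is \emph{$A$-regular} if it contains points $u^+,u^-$ such that, for all $1\le j\le J$,
\begin{equation}\label{reg}
\pm W_j(u^\pm)\ge b_j-\kappa k-A,\qquad
Z_j:=\sum_I\sup_Ie^{\beta(|W_j|-b_j)}\le e^{A+\kappa k}.
\end{equation}
Here $I$ runs over the intervals of level $j$ in the cell. If every $W_j$ is changed by at most $E$ in supremum norm, an $A$-regular cell remains $(A+3E)$-regular.

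\begin{lemma}\label{model}
There are absolute constants $A,c>0$ such that, with $\P$-probability $1-O(e^{-cn})$, at least $0.9n$ cells are $A$-regular. For any given continuous function $F$, with the same probability at least $0.9n$ cells satisfy $\osc_{I_a}(W_J-F)\ge2b_J-2A$.
\end{lemma}

We first record a known property of the binary branching random walk $(Y_v)$ with centered Gaussian steps of variance $\frac12\log2$.

\begin{lemma}\label{brw}
There is $q\in(0,1)$ such that $\E\big(\sum_{|v|=j}e^{\beta(Y_v-b_j)}\big)^q\ll1$ uniformly in $j\ge1$.
\end{lemma}
\begin{proof}
By \cite[Theorem 3]{AR}, $\P(\max_{|v|=i}Y_v>b_i+s)\ll e^{-\delta s}$ for some $\delta\in(0,1)$. Also $b_i\le ib_j/j+O(1)$ for $i\le j$. Put $f(i)=2\delta^{-1}\log(1+\min(i,j-i))$. For $s\ge1$, outside an event of probability $O(e^{-\delta s})$ we thus have
\[
Y_v\le ib_j/j+s+f(i)\qquad(|v|=i\le j).
\]
The ballot theorem with a logarithmic barrier \cite[Section 2]{BDZ} says that a centered Gaussian walk stays below $s+f(i)$ and ends at time $j$ in $[s-x-1,s-x]$ with probability $O(s(1+x)j^{-3/2})$, for $x\ge0$.

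Removing the drift $b_j/j$ introduces the density $\exp(-b_j^2/(j\log2)-\nu(Y_v-b_j))$, where $\nu=2b_j/(j\log2)\in[0,2]$. For $Y_v-b_j\in[s-x-1,s-x]$ this is $O(2^{-j}j^{3/2}e^{2x})$. So the expectation of our sum on the good event is
\[
\ll\sum_{x\ge0}s(1+x)e^{2x}e^{\beta(s-x)}\ll e^{3s}.
\]
The sum therefore exceeds $e^{4s}$ with probability $O(e^{-\delta s})$. Take $q=\delta/8$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{model}]
We may assume that $n$ is large.

\emph{Step 1: passage to a Gaussian field.} Let $B$ be a standard complex Brownian motion, and for $j\ge1$ put
\[
\mathcal X_j(u)=\Im\int_{\lambda_{j-1}}^{\lambda_j}\hat\omega(\xi/\lambda_J)e^{-iu\xi}\,\frac{dB(\xi)}{\sqrt\xi}.
\]
Cut $(\lambda_{j-1},\lambda_j]$ into blocks $(\xi,\xi+\tau]$ with $\tau\asymp e^{-\lambda_j/20}$. By RH, a block contains $N=(1+O(\tau))\tau e^\xi/\xi$ of the numbers $\log p$. By the central limit theorem in quadratic Wasserstein distance \cite{Zha}, the sum $N^{-1/2}\sum z_p$ over a block can be coupled to $\tau^{-1/2}(B(\xi+\tau)-B(\xi))$ with $L^2$ error $O(N^{-1/2}\log N)=O(\tau)$. Do this independently for all blocks.

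For $u\in[0,2\pi]$, the difference $X_j(u)-\mathcal X_j(u)$ is then a sum of independent centered terms, one per block, each of variance $O(\tau^3/\lambda_j)$. So it has $L^2$ norm $O(\tau)$, and likewise its derivative has $L^2$ norm $O(\lambda_j\tau)$. By the inequalities of Sobolev and Markov,
\[
\sum_j\sup_{[0,2\pi]}|X_j-\mathcal X_j|\le1
\]
with probability $1-O(e^{-c\lambda_0})$. We may therefore replace $X_j$ by $\mathcal X_j$. After rescaling and translating, $\lambda_j=2^j$ and $I_a=[3a,3a+1)$.

\emph{Step 2: one cell.} We show that a given cell is $A$-regular with probability tending to $1$ as $A\to\infty$, uniformly in $J$.

The formula for $\mathcal X_j$ extends $W_j$ to a harmonic function of complex $u$. For $|v|,|v'|\le2^{-j}$ and real $u,u'$ with $|u-u'|\le3$,
\begin{equation}\label{cov}
\E\,W_j(u+iv)W_j(u'+iv')=\tfrac12\log\min(2^j,|u-u'|^{-1})+O(1).
\end{equation}
By subharmonicity, $\sum_I\sup_Ie^{\pm\beta W_j}$ for the cell $[0,1)$ is $O(2^j)$ times the average of $e^{\pm\beta W_j}$ over $[-1,2]\times[-2^{-j},2^{-j}]$. On each third of this rectangle, \eqref{cov} is at least the covariance of the branching random walk indexed by dyadic intervals, less a constant. The variances agree up to $O(1)$. Kahane's inequality \cite{Kah} says that increasing the covariance of a Gaussian field decreases the expectation of a concave function of its normalized exponential integral. After adding an independent constant Gaussian to $W_j$, we deduce from Lemma \ref{brw} that $\E Z_j^q\ll1$.

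Next, \cite[Theorem 1.2]{DRZ} says that for a centered Gaussian field on $2^{-J}\mathbb Z\cap[0,1)$ with covariance \eqref{cov} (where $j=J$), the maximum minus $b_J$ is tight. So if $A_0$ is large, then with probability close to $1$ there is a grid point $u^+$ with $W_J(u^+)\ge b_J-A_0$, and $Z_j\le A_0(k+1)^{2/q}$ for all $j$.

Condition on $W_j$, and count the grid points $u$ with
\[
W_j(u)<b_j-\kappa k-A\quad\text{and}\quad W_J(u)\ge b_J-A_0 .
\]
The increment $W_J(u)-W_j(u)$ is independent of $W_j$ and has variance at most $\frac k2\log2$. Each interval of level $j$ contains $2^k$ grid points, and $b_J-b_j\ge k\log2-\frac34\log(k+1)$. Chernoff's bound with exponent $2+2\kappa$ shows that the conditional expectation of the count is at most
\[
e^{3A_0-\kappa A}(k+1)^2(2/e)^{\kappa^2k}Z_j .
\]
Restrict the $j$th count to the event $Z_j\le A_0(k+1)^{2/q}$ and sum over $j$. The total tends to $0$ as $A\to\infty$. So $u^+$ satisfies \eqref{reg} with probability close to $1$. The point $u^-$ is found in the same way.

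\emph{Step 3: many cells.} By Plancherel's theorem, $\mathcal X_j(u)=\Im\int K_j(u-x)\,d\tilde B(x)$, where $d\tilde B$ is a complex white noise and
\[
K_j(x)=\frac1{\sqrt{2\pi}}\int_{2^{j-1}}^{2^j}\hat\omega(\xi/2^J)\frac{e^{-ix\xi}}{\sqrt\xi}\,d\xi .
\]
For $|x|\ge1$, integration by parts gives $K_j'(x)\ll2^{j/2}/|x|$ and
\begin{equation}\label{kernel}
K_j(x)=\frac{\alpha_je^{-i2^jx}+\alpha_j'e^{-i2^{j-1}x}}x+O\Big(\frac{2^{-j/2}}{x^2}\Big),\qquad\alpha_j,\alpha_j'\ll2^{-j/2}.
\end{equation}
For $u\in I_a$, define the \emph{local field} by restricting the integral to $x\in[3a-1,3a+2)$, and let $E_{a,j}(u)$ be the rest. The local fields of different cells are independent.

The variances of $E_{a,j}(u)$ and $E_{a,j}'(u)$ are $O(2^{-j})$ and $O(2^j)$. Since $\sup E^4\le\int E^4+4\int|E^3E'|$ on a unit interval, we get $\E\sup_{I_a}|E_{a,j}|\ll2^{-j/4}$. So $E_a=\sum_j\sup_{I_a}|E_{a,j}|$ has mean $O(1)$.

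If $u_a\in I_a$ and $x\in[3a'-1,3a'+2)$ with $a'\ne a$, then $(u_a-x)^{-1}=(3a-3a')^{-1}+O((a-a')^{-2})$. By \eqref{kernel} and Hilbert's inequality, every sum $\sum_a\pm E_{a,j}(u_a)$ thus has variance $O(2^{-j}n)$. Hence $\sum_aE_a$ is the supremum of a Gaussian process with variances $O(n)$. By Gaussian concentration, $\sum_aE_a\le Cn$ with probability at least $1-e^{-n}$. In that case $E_a\le20C$ for at least $0.95n$ cells.

By Step 2 and the bound on $\E E_a$, each local field is $A_1$-regular with probability as close to $1$ as we wish, if $A_1$ is large. By independence, at least $0.95n$ of them are $A_1$-regular with probability at least $1-e^{-n}$. This proves the first assertion.

For the second, Anderson's inequality gives $\P(\osc_{I_a}(W_J-F)\le V)\le\P(\osc_{I_a}W_J\le V)$ for the Gaussian field, since oscillation is a seminorm. Thus Step 2 supplies the estimate for one cell, and Step 3 applies unchanged.
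\end{proof}

\section{Contribution of the Dirichlet polynomial}
We now pass from $\P$ to $\P_T$.

\begin{lemma}\label{key}
There are absolute constants $C,c>0$, and constants $C_J$ depending only on $J$, with the following properties.
\begin{enumerate}
\item[(a)] If $C2^Jn^2\le L$, then with $\P_T$-probability $1-O(e^{-cn})$ some cell satisfies $\osc_{I_a}P_{\lambda_J}\ge2b_J-C$.
\item[(b)] If $C_Jn^2\le L$, the same holds for $P_{\lambda_J}-F$, where $F$ is any given continuous function.
\end{enumerate}
\end{lemma}

The proof uses one moment bound.

\begin{lemma}\label{quad}
Let $\lambda>0$ and $|a_p|\le1$, and let $U\subset[0,4\pi]$ be measurable. Put
\[
Q=\lambda\int_U\Big(\Im\sum_{\log p\le\lambda}a_p\frac{\log p}\lambda\,\frac{z_p}{p^{1/2+iu}}\Big)^2du .
\]
Then $\E Q^m\le(Cm)^m$ for all positive integers $m\ge\lambda\meas U$, with $C$ absolute.
\end{lemma}
\begin{proof}
By Mertens' theorem $\E Q\ll\lambda\meas U$. If $f$ is supported in $[0,4\pi]$, then
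\[
\sum_p\frac{\log p}p|\hat f(\log p)|^2\ll\sum_{r\ge0}\sup_{[r,r+1]}|\hat f|^2\ll\int\big(|\hat f|^2+|\hat f'|^2\big)\ll\|f\|_2^2 .
\]
By duality, $\sqrt Q$ is an $O(1)$-Lipschitz function of $z$ in the Euclidean norm. Each $z_p$ is a Lipschitz image of a standard Gaussian. Gaussian concentration now gives $\|\sqrt Q\|_{2m}\le\sqrt{\E Q}+O(\sqrt m)$.
\end{proof}

\subsection{The search}
Let $A$ be as in Lemma \ref{model}, let $H$ be a large absolute constant, and put
\[
\theta_j=H2^{(J-j)/20},\qquad N_j=\lceil n\theta_j\rceil,\qquad m_j=\lceil n\theta_j^{10}\rceil .
\]
Then $\sum_jm_j\lambda_j\ll H^{10}n\lambda_J\ll H^{10}2^Jn^2(\log T)/L$. If $C$ in Lemma \ref{key}(a) is large in terms of $H$, we therefore have
\begin{equation}\label{budget}
\sum_{j=1}^Jm_j\lambda_j\le\tfrac13\log T .
\end{equation}

Fix a real Schwartz function $\phi$ with $\int\phi^2=1$ and $\hat\phi$ supported in $[-1,1]$. The \emph{noise variables} $\xi$ below are independent of each other and of $z$, and have density $\phi^2$. We keep the notation $\P,\P_T$ for the joint laws.

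In each cell we run the following search. At stage $j=1,\dots,J$, at most $\theta_j$ intervals of level $j$ are \emph{active}. At stage $1$ both halves of the cell are active.
\begin{enumerate}
\item Cut each active interval into $\lceil\theta_j^2\rceil$ equal pieces. At the left endpoint $u$ of each piece, observe $\theta_j^2X_j(u)+\xi$ with a new noise variable $\xi$.
\item On that piece, let $\widehat X_j$ be the observation divided by $\theta_j^2$. On the active intervals put $\widehat W_j=\widehat X_1+\dots+\widehat X_j$.
\item If $j<J$, retain the active intervals on which $\sup|\widehat W_j|\ge b_j-\kappa k-A-1$. Their halves are active at the next stage. If this would give more than $\theta_{j+1}$ intervals, abandon the cell instead.
\end{enumerate}
A cell is \emph{successful} if $\widehat W_J$ has oscillation at least $2b_J-2A-2$ on a nonempty final active set. This depends only on the observations. A cell is \emph{accurate} if $|\widehat W_j-W_j|\le1$ on the active set at every stage.

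An accurate $A$-regular cell is successful. Indeed, by \eqref{reg} the intervals containing $u^\pm$ are always retained, and the number of retained intervals is at most
\[
Z_je^{\beta(\kappa k+A+2)}\le e^{4A+6+4\kappa k}\le\theta_{j+1}/2 .
\]

We pad the observations with pure noise, so that each cell has exactly $\lfloor\theta_j\rfloor\lceil\theta_j^2\rceil$ of them at stage $j$. The observations of all cells at stage $j$ then form a vector $o_j=\mathbf X_j+\boldsymbol\xi_j$. For fixed $o_1,\dots,o_{j-1}$, the entries of $\mathbf X_j$ are real linear forms in the variables $z_p$ of $X_j$.

Let $Q_{a,j}$ be the integral of $\lambda_jX_j^2+\lambda_j^{-1}(X_j')^2$ over the active set of $I_a$ at stage $j$, and put $Q_j=\sum_aQ_{a,j}$. For fixed earlier observations, Lemma \ref{quad} and the inequalities of Sobolev and Cauchy give
\begin{equation}\label{Qj}
\E Q_j^m\le(C_1m)^m\quad(m\ge N_j),\qquad\|\mathbf X_j\|_1^2\le8n\theta_j^9Q_j,
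\end{equation}
where $C_1$ is absolute and independent of $H$.

\subsection{Comparison of the two laws}
\begin{lemma}\label{transfer}
If an event $\mathcal A$ depends only on the observations, then $\P_T(\mathcal A)\ll\P(\mathcal A)+e^{-n}$. Under both laws, at least $0.9n$ cells are accurate with probability $1-O(e^{-n})$.
\end{lemma}
\begin{proof}
Let $\phi_j$ be the product of the values of $\phi$ at the entries of $o_j-\mathbf X_j$, and put $\Phi_j=\phi_1\cdots\phi_j$. Given $z$, the density of $(o_1,\dots,o_j)$ is $\Phi_j^2$. Let $\tilde\phi_j$ be the Taylor polynomial of $\phi_j$ in $\mathbf X_j$ of degree $m_j-1$, and put $\tilde\Phi_j=\tilde\phi_1\cdots\tilde\phi_j$. Plancherel's theorem, the support of $\hat\phi$ and \eqref{Qj} give
\[
\int(\phi_j-\tilde\phi_j)^2\,do_j\le\Big(\frac{\|\mathbf X_j\|_1^{m_j}}{m_j!}\Big)^2\le R_j:=\Big(\frac{8e^2n\theta_j^9Q_j}{m_j^2}\Big)^{m_j}.
\]
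For fixed earlier observations, $R_j$ is a sum of squares of polynomials of degree $m_j$. Under $\P$ it is independent of $\tilde\Phi_{j-1}$, and $\E R_j\le e^{-2m_j}$ if $H$ is large.

For a function $\Psi$ of $z$ and $o_1,\dots,o_j$, put $\|\Psi\|^2=\E\int\Psi^2\,do$ and $\|\Psi\|_T^2=\E_T\int\Psi^2\,do$. Consider the identity
\[
\Phi_j-\tilde\Phi_j=\phi_j(\Phi_{j-1}-\tilde\Phi_{j-1})+(\phi_j-\tilde\phi_j)\tilde\Phi_{j-1}.
\]
Multiplication by $\phi_j$ preserves both norms, because $\int\phi_j^2\,do_j=1$. By \eqref{budget}, we may apply \eqref{mv} to $R_j\tilde\Phi_{j-1}^2$ for each fixed value of the observations. So the last term has norm at most $2e^{-m_j}\|\tilde\Phi_{j-1}\|$ in both norms. The $m_j$ are large and strictly decreasing. By induction, $\|\tilde\Phi_j\|\le2$ and
\begin{equation}\label{close}
\|\Phi_j-\tilde\Phi_j\|+\|\Phi_j-\tilde\Phi_j\|_T\ll e^{-m_j}.
\end{equation}
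Using \eqref{mv} again for fixed observations, we obtain
\[
\P_T(\mathcal A)^{1/2}=\|1_{\mathcal A}\Phi_J\|_T\le2\|1_{\mathcal A}\tilde\Phi_J\|+O(e^{-n})\le2\P(\mathcal A)^{1/2}+O(e^{-n}).
\]
This is the first assertion.

For the second, majorize the indicator of $\{Q_j>e^2C_1N_j\}$ by $(Q_j/e^2C_1N_j)^{N_j}$ after replacing $\Phi_{j-1}$ by $\tilde\Phi_{j-1}$. By \eqref{mv}, \eqref{Qj} and \eqref{close}, this event has probability $O(e^{-2N_j})$ under both laws. So with probability $1-O(e^{-n})$ we have $Q_j\le e^2C_1N_j$ for all $j$. The number of cells with $Q_{a,j}>\theta_j^{3/2}$ for some $j$ is then $O(n\sum_j\theta_j^{-1/2})$, which is at most $n/20$ for large $H$. In every other cell, $X_j$ varies by at most $\theta_j^{-1}Q_{a,j}^{1/2}\le\theta_j^{-1/4}$ on each piece.

The probability that a given cell has a noise variable with $|\xi|>\theta_j$ at some stage $j$ is $\ll\sum_j\theta_j^3\theta_j^{-4}\ll1/H$. These events are independent. So at most $n/20$ of them occur, with probability at least $1-e^{-n}$. In the remaining cells the total error is at most $\sum_j(\theta_j^{-1/4}+\theta_j^{-1})\le1$.
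\end{proof}

\begin{proof}[Proof of Lemma \ref{key}]
By Lemmas \ref{model} and \ref{transfer}, at least $0.8n$ cells are successful with $\P$-probability $1-O(e^{-cn})$. By Lemma \ref{transfer} the same holds under $\P_T$. So with $\P_T$-probability $1-O(e^{-cn})$, at least $0.7n$ cells are both successful and accurate. On these, $\osc W_J\ge2b_J-2A-4$.

Let $Q_0$ be the integral of $\lambda_0^{-1}(X_0')^2$ over all cells. By Lemma \ref{quad} and \eqref{mv}, $Q_0\ll n$ with $\P_T$-probability $1-O(e^{-n})$. Then $\osc_{I_a}X_0\ll1$ for at least $0.9n$ cells. This proves (a).

For (b), increase $H$ so that $H\ge2^J$, and keep every interval active. Then \eqref{budget} holds if $C_J$ is large. Call a cell successful if $\osc(\widehat W_J-F)\ge2b_J-2A-2$ on it. The same argument applies, with the second assertion of Lemma \ref{model} in place of the first.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{gram}}
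\begin{proof}[Proof of Theorem \ref{main}]
Let $C'$ be a large absolute constant, and take the least $J\ge1$ with $b_J\ge b(\ell)+C'$. Then $2^J\ll\ell$. Put $n=\lfloor\sqrt{L/(C2^J)}\rfloor$. If $n$ is bounded the theorem is trivial, so assume that $n$ is large. Then $n\gg\sqrt{L/\ell}$ and $\lambda_Jh\gg\sqrt L$, and Lemma \ref{conv} applies with $\lambda=\lambda_J$. Together with Lemma \ref{key}(a) and \eqref{oscM}, it gives
\[
\pi\Delta_L(t)\ge2b_J-O(1)>2b(\ell)
\]
with $\P_T$-probability $1-O(e^{-cn})$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{fhk}]
We may assume $y\ge\log2\pi$. Take $L=(\log T)/2\pi$ and $\ell=e^{-y}\log T$. If $\ell<3$, the set in question is empty. Otherwise $b(\ell)\ge b(\log T)-y$. Since $\sup_{[t,t+1]}|S|\ge\Delta_L(t)/2$, Theorem \ref{main} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gram}]
We use a window of $L/2$ mean spacings, so that $h=\pi L/\log T$. Fix a large absolute constant $J$, and put $n=\lfloor\sqrt{L/2C_J}\rfloor$ and $\lambda=\lambda_J$. We may assume that $L$ is large in terms of $J$. Both $\lambda h$ and $R=(\log T)/\lambda$ are $\asymp_J\sqrt L$.

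Call $t$ \emph{crowded} if some interval of length $1/\lambda$ in $[t,t+2h]$ contains more than $3R$ ordinates. By \cite[Lemma 5]{Dob}, $\P_T(N(t+1/\lambda)-N(t)\ge R)\ll e^{-dR}$ for an absolute $d>0$. So the crowded $t$ have probability $O(Le^{-dR})$.

Let $\mathcal G$ be the union of the disjoint intervals $[g_r,g_r+1/\log T]$ over the indices $r$ being counted. It suffices to show that $\P_T(\mathcal G)\ll e^{-c\sqrt L}$. If every point of $\mathcal G$ is crowded we are done. Otherwise fix an uncrowded $t'\in\mathcal G$, with index $r'$. Let $t\in\mathcal G$ be any uncrowded point, with index $r$.

Put $n_t(u)=N(t+u)-N(g_r+0)$, and define $n_{t'}$ likewise. By \eqref{rvm}, $g_{r+i}-g_r=g_{r'+i}-g_{r'}+O(1/\log T)$ for $i\le L$. The two words agree, so for a suitable $s\ll1/\log T$,
\[
n_t(u)\le n_{t'}(u+s),\qquad n_{t'}(u)\le n_t(u+s)\qquad(0\le u\le h).
\]
Write $E(x)=N(x+s)-N(x)$. By \eqref{rvm} there is a number $a$, independent of $u$, such that
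\[
\big(S(t+u)-S(t)\big)-\big(S(t'+u)-S(t')\big)=a+O\big(1+E(t+u)+E(t'+u)\big).
\]
Taking $u=0$ gives $a\ll R$. For $u\in[h/3,2h/3]$ we have
\[
\int_0^h\omega_\lambda(v-u)\,dv=1+O((\lambda h)^{-4}),\qquad\int_0^hE(t+v)\omega_\lambda(v-u)\,dv\ll s\lambda R\ll1,
\]
and the same for $t'$. Hence $M_t-M_{t'}$ has oscillation $O(1)$ on $[h/3,2h/3]$, with a constant independent of $J$. If $J$ is large enough, $t$ must therefore be exceptional in Lemma \ref{conv}, or in Lemma \ref{key}(b) with $F=M_{t'}$. These sets have probability $O(e^{-cn})$.
\end{proof}

\section{Proof of Theorem \ref{lower}}
Choose $\rho$ with $1-\alpha^2<\rho<\min(\frac12,2-2\alpha)$. Then choose $\alpha'\in(0,\alpha)$ and a small $\eta>0$ with
\[
(1+\eta)(1-\rho)<\alpha'^2,\qquad2\rho+4\eta<1,\qquad\rho+\eta<2-2\alpha .
\]
Constants may depend on these choices, and $o(1)$ refers to $L\to\infty$. A \emph{form} is a sum $U=\Im\sum a_pz_p$, and we write $\sigma^2(U)=\sum|a_p|^2$. Comparison with Gaussian moments gives
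\begin{equation}\label{gauss}
\E U^{2k}\le\sqrt2\,\big(k\sigma^2(U)/e\big)^k .
\end{equation}

\subsection{The resonator}
Put $\lambda=L^\rho/h$, let $\mathcal P$ be the set of primes in $(L^4,e^\lambda]$, and let
\[
Y(u)=\Im\sum_{p\in\mathcal P}z_pp^{-1/2-iu}.
\]
Choose $i_0$ with $2^{i_0}\asymp L^{\rho+\eta}$. Let $Y_1,\dots,Y_D$ be the increments of $Y$ over the dyadic subintervals of $[0,h]$ of length at least $2^{-i_0}h$. Thus $D\asymp L^{\rho+\eta}$. With $N=\lceil L^{1+\eta}\rceil$, define
\[
\psi(x)=\Big(\frac{\sin(Nx/L)}{N\sin(x/L)}\Big)^{2\lceil3/\eta\rceil},\qquad G=\prod_{i\le D}\psi(Y_i),\qquad G_j=\prod_{i\ne j}\psi(Y_i).
\]
The function $\psi$ is a trigonometric polynomial with nonnegative coefficients and frequencies $O(L^\eta)$. It satisfies $0\le\psi\le1=\psi(0)$, and $\psi(x)\le L^{-5}$ when $x$ is at distance at least $1/\log L$ from $\pi L\mathbb Z$. The constant term of $\psi^2$ is the largest of its $O(N)$ coefficients, so it is at least $L^{-2}$.

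If $\xi_i\ll L^\eta$, all coefficients $a_p$ of the form $\sum\xi_iY_i$ have modulus at most $1$, because $p>L^4$. So $\E\exp(\mathrm i\sum\xi_iY_i)=\prod_pJ_0(|a_p|)>0$, where $J_0$ is the Bessel function. In expanding $\E G^2$ we may therefore drop any terms. This gives
\begin{equation}\label{pos}
w:=\E G^2\ge L^{-2D},\qquad\E G_j^2\le L^2w .
\end{equation}

Let $m=\lceil L^{\rho+4\eta}\rceil$. Then $m\lambda=o(\log T)$ and $D\log L=o(m)$. We claim that under $\P$,
\begin{equation}\label{l1}
\Big\|\sum_i|Y_i|\Big\|_{4m}\ll\sqrt{Dm}\,\log L .
\end{equation}
For the increments of length $d=2^{-i}h$, split $Y$ into the part with $\log p\le1/d$ and $O(\log L)$ parts with $\mu/2<\log p\le\mu$. Bound the increments of the first part by the integral of its derivative. Bound the values of the other parts by Sobolev's inequality on intervals of length $1/\mu$. By Cauchy's inequality and Lemma \ref{quad}, each part contributes $O(\sqrt{2^im})$. Summing gives \eqref{l1}. The bound also holds under $\P_T$, by applying \eqref{mv} to the $2^D$ polynomials $(\sum\pm Y_i)^{2m}$.

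Let $R$ be the Taylor polynomial of $G$ in $Y_1,\dots,Y_D$ of degree $m-1$. Bernstein's inequality for the bounded function $s\mapsto\prod\psi(sY_i)$ gives $|G-R|\le(CL^\eta\sum|Y_i|)^m/m!$. By \eqref{l1}, $\|G-R\|_4\le e^{-m}$ under both laws. The same argument applies to each $G_j$. By \eqref{mv} and \eqref{pos},
\begin{equation}\label{weights}
\E_TG^2\asymp\E R^2\asymp w,\qquad\E_TG_j^2\ll L^2w .
\end{equation}

Let $\Q$ be the probability measure with density proportional to $G^2$ with respect to $\P_T$. Since $G\le1$, every event satisfies $\P_T\gg w\,\Q$. Also $D\log L=o((L/\ell)^2)$. It therefore suffices to prove that $\pi\Delta_L(t)\le(2\alpha'+o(1))\log L$ with $\Q$-probability $1-o(1)$.

\subsection{Estimates under the resonator}
We use two consequences of the construction. Call a form \emph{negligible} if it is supported on $\mathcal P$ and has $\sigma^2\le1/L$. For such a form $U$, \eqref{mv} and \eqref{gauss} give $\P_T(|U|>1)\le e^{-m}$. Hence $\Q(|U|>1)\le L^{-2}$.

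Next let $k\le2\log L$, and let $U$ be supported on primes outside $\mathcal P$ with $24k\log p\le\log T$. Under $\P_T$ we have $\|GU^k\|_2\le\|RU^k\|_2+\|G-R\|_4\|U^k\|_4$, and under $\P$ the variables $R$ and $U$ are independent. So \eqref{mv}, \eqref{gauss} and \eqref{weights} give
\begin{equation}\label{twist}
\E_\Q U^{2k}\ll\big(k\sigma^2(U)/e\big)^k .
\end{equation}

Let $\mathcal W$ be the grid of $\lceil L\rceil+1$ equally spaced points from $0$ to $h$. Each bound below holds with $\Q$-probability $1-o(1)$, simultaneously for all indices $j$ and all $u\in\mathcal W$.

By \eqref{weights}, each $Y_j$ is within $1/\log L$ of $\pi L\mathbb Z$, except with $\Q$-probability $O(L^{-8})$. Since $Y_j/L$ is negligible, we get $|Y_j|\le1/\log L$ for all $j$. Hence $Y(u)-Y(0)\ll1$ at the multiples of $d=2^{-i_0}h$ in $[0,h]$. For $u\in\mathcal W$, interpolate $Y(u)$ from $q=\lceil1/\eta\rceil$ neighboring multiples of $d$ by Lagrange's formula. The coefficients are bounded and sum to $1$. The error is a form with $\sigma^2\ll(d\lambda)^{2q}\ll L^{-2}$, so it is negligible. Thus $Y(u)=Y(0)+O(1)$ on $\mathcal W$.

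Put
\[
k_1=\lceil(1+\eta)\log L\rceil,\qquad k_2=\Big\lceil\frac{\log L}{\sqrt{\log\log L}}\Big\rceil,\qquad\mu_i=\frac{\log T}{24k_i}.
\]
Selberg's approximation on RH \cite[Theorem 14.21]{Tit} states that
\[
\pi S(t)=\Im D_{\varphi_1,\mu_2}(t)+O\big(|D_{\varphi_2,\mu_2}(t)|+k_2\big),
\]
where $\varphi_1(x)=e^{-2x}\min(1,2-2x)$ and $\varphi_2(x)=x\varphi_1(x)$ on $[0,1]$. Apply \eqref{powers}. The primes of $\mathcal P$ contribute $Y(u)$, up to forms with $\sigma^2\ll(\lambda/\mu_2)^2$, which are negligible. The oscillation of $\Sigma$ on the window is $O(1)$ if $L\le\sqrt{\log T}$, and $O(\log\log L)$ otherwise. So for $u\in\mathcal W$,
\[
\pi S(t+u)=Y(0)+\Im\Sigma(t)+U_1+O\big(|U_2|+|U_3|+|U_4|+k_2\big),
\]
where the $U_i$ are forms, depending on $u$, supported outside $\mathcal P$. Here $U_1$ and $U_2$ are the parts of the $\varphi_1$ sum with $\log p\le\mu_1$ and with $\mu_1<\log p\le\mu_2$, and $U_3,U_4$ are the real and imaginary parts of the $\varphi_2$ sum. By Mertens' theorem,
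\[
\sigma^2(U_1)\le(1-\rho+o(1))\log L,\qquad\sigma^2(U_i)\ll\log\log L\quad(i=2,3,4).
\]

Now \eqref{twist} with $k=k_1$ gives $\Q(|U_1|>\alpha'\log L)\ll e^{-k_1}\le L^{-1-\eta}$. With $k=k_2$ it gives $\Q(|U_i|>k_2)\le L^{-2}$ for $i=2,3,4$. Hence $\pi S(t+u)$ stays within $(\alpha'+o(1))\log L$ of a constant on $\mathcal W$. Since $N$ is increasing, \eqref{rvm} extends this to all $u\in[0,h]$ at a cost of $O(1)$. Therefore $\pi\Delta_L(t)\le(2\alpha'+o(1))\log L\le2b(\ell)$, as required.\qed

\end{document}
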